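\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Lc}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1:} }

\title{Uniform Stability of KdV--Burgers Shocks\\ for All Viscosity and Dispersion Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider shocks of the Korteweg--de Vries--Burgers equation with arbitrary viscosity $\e>0$ and dispersion $\delta>0$, under arbitrarily large perturbations. We prove that the $L^2$ distance from the solution to the translates of the Riemann shock never exceeds its initial value by more than $C(s\e+s^2\delta/\e)^{1/2}$. Here $2s$ is the jump and $C$ is an absolute constant. This error has the size of the oscillatory shock layer, and every perturbation is eventually absorbed into an exponentially localized layer of that size. For general bounded data, the same method gives the Hopf--Lax formula at all times, with an error that is optimal up to a logarithm. This yields a rate for the zero viscosity-dispersion limit after shocks form. The proofs rest on a Lyapunov functional that involves neither the shock profile nor a shift, and on a maximum principle for the Lax operator.
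\end{abstract}

\section{Introduction}
This paper concerns the Korteweg--de Vries--Burgers (KdVB) equation
\begin{equation}\label{kdvb}
u_t+\Big(\frac{u^2}{2}\Big)_x=\e u_{xx}-\delta u_{xxx},\qquad u(0,x)=u_0(x),
\end{equation}
for $t>0$ and $x\in\R$, with constants $\e,\delta>0$. It is the basic model of a weakly damped undular bore. Given states $u_->u_+$, put
\[
s=\frac{u_--u_+}{2},\qquad \sigma=\frac{u_-+u_+}{2}.
\]
Bona--Schonbek \cite{BS} constructed a traveling wave $\tilde u(x-\sigma t)$ that tends exponentially to $u_\pm$ at $\pm\infty$ and satisfies $-s<\tilde u-\sigma<2s$. Its shape depends on the number $\kappa=\delta s/\e^2$. It is monotone for $\kappa\le1/4$ and oscillates infinitely often for $\kappa>1/4$. For large $\kappa$ it is a long train of waves whose amplitude is comparable to the jump.

Pego \cite{Pego} proved that the monotone profiles are stable under small perturbations. For large perturbations, the established method is $L^2$-contraction up to a shift. It is due to Leger \cite{Leger} for inviscid shocks and to Kang--Vasseur \cite{KV} for viscous ones. For \eqref{kdvb}, Barker--Bronski--Hur--Yang \cite{BBHY} reduced contraction to a spectral condition, which they verified with computer assistance for $0.2533<\kappa<3.9$. Chen--Eun--Kang--Shen gave analytic proofs for $1/4<\kappa<1/2$ in \cite{CEKS} and for $\kappa\le1/4$ in \cite{CEKS2}. Multidimensional versions are in \cite{BCH,CRS}.

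The main application in \cite{CEKS} is a uniform stability estimate. Replace $(\e,\delta)$ by $(\nu\e,\nu^2\delta)$, which leaves $\kappa$ fixed. Then, for all time, the distance from the solution to a shifted Riemann shock exceeds the initial distance by at most $C\sqrt\nu$. The method cannot reach large $\kappa$, because the contraction property is false there (Proposition \ref{prop:sharp}).

We prove the uniform stability estimate for every pair $(\e,\delta)$ and every shock strength, with an absolute constant. We use no information about the oscillations of $\tilde u$. Instead we weight the entropy by a function of the antiderivative of the solution itself.

The same device applies far from any single shock. The classical results on the zero viscosity-dispersion limit, by Schonbek \cite{Schonbek} and LeFloch--Natalini \cite{LN}, assume that $\delta$ is at most of order $\e^2$. They use compactness and give no rate. Perthame--Ryzhik \cite{PR} showed that for traveling waves the relevant small parameter is $\delta/\e$. We obtain an error estimate in terms of $\e$ and $\delta/\e$ for general data.

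\subsection{Main Results}
Let $\underline u$ be a smooth monotone function equal to $u_\pm$ for $\pm x\ge1$. We always assume $u_0-\underline u\in H^1(\R)$. For any $u_\pm\in\R$, equation \eqref{kdvb} then has a unique global solution with
\[
u-\underline u\in C([0,T];H^1)\cap L^2(0,T;H^2)\qquad\text{for all }T>0;
\]
see \cite[Appendix A]{CEKS}. By parabolic smoothing, $u-\underline u\in C^\infty((0,\infty);H^j)$ for every $j$.

We write $\|\cdot\|$ for the norm of $L^2(\R)$. The letters $c,C$ denote positive absolute constants. Let $\bar u^Y$ equal $u_-$ for $x<Y$ and $u_+$ for $x>Y$, and let $\bar u=\bar u^0$. The width of the shock layer is measured by
\[
W=\frac{\e}{s}+\frac{\delta}{\e}.
\]

\begin{theorem}\label{thm:main}
Let $\e,\delta>0$ and $u_->u_+$ be arbitrary. Let $\sigma t+X(t)$ be any minimizer of $Y\mapsto\|u(t)-\bar u^Y\|$.
\begin{enumerate}
\item[(1)] For every $t\ge0$,
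\begin{equation}\label{stab}
\|u(t)-\bar u^{\sigma t+X(t)}\|\le\|u_0-\bar u\|+Cs\sqrt W .
\end{equation}
\item[(2)] For every $R\ge0$,
\begin{equation}\label{absorb}
\limsup_{t\to\infty}\int_{|x-\sigma t-X(t)|>R}|u(t,x)-\bar u^{\sigma t+X(t)}(x)|^2dx\le Cs^2We^{-R/(CW)}.
\end{equation}
\item[(3)] With $\Ec=\|u_0-\bar u\|+s\sqrt W$, the shift satisfies
\begin{equation}\label{shift}
|X(t)|\le C\big(\Ec^2/s^2+\Ec\sqrt{t/s}\big).
\end{equation}
\end{enumerate}
The constant $C$ is independent of $\e$, $\delta$, $u_\pm$, $u_0$, $R$ and $t$.
\end{theorem}

\begin{remark}
(1) The scaling $(\nu\e,\nu^2\delta)$ multiplies $W$ by $\nu$. Thus \eqref{stab} gives the rate $\sqrt\nu$ of \cite{CEKS} for every $\kappa$. It also allows $\kappa\to\infty$.

(2) Applying \eqref{absorb} to the traveling wave gives $\min_Y\|\tilde u-\bar u^Y\|\le Cs\sqrt W$. Hence \eqref{stab} implies
\[
\inf_Y\|u(t)-\tilde u(\cdot-Y)\|\le\|u_0-\tilde u\|+Cs\sqrt W .
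\]
So contraction toward the profile holds for all $\kappa$ up to an error that does not accumulate in time.

(3) Estimate \eqref{absorb} does not identify the solution inside the layer. We do not prove that large perturbations converge to a translate of $\tilde u$. Beyond the range of the contraction method, that question remains open.
\end{remark}

We turn to general data. Let $h$ be the potential of $u$, defined by
\begin{equation}\label{pot}
h_x=u,\qquad h_t=-\tfrac12u^2+\e u_x-\delta u_{xx},\qquad h(0,0)=0 .
\end{equation}
The entropy solution of the inviscid Burgers equation with datum $u_0$ is $u^E=h^E_x$, where
\[
h^E(t,x)=\min_{y\in\R}\Big(h(0,y)+\frac{(x-y)^2}{2t}\Big).
\]

\begin{theorem}\label{thm:limit}
Let $\e,\delta,M>0$ and $u_\pm\in\R$ be arbitrary, and suppose $|u_0|\le M$. Put $\Lambda=\e+M\delta/\e$.
\begin{enumerate}
\item[(1)] For every $t>0$,
\begin{equation}\label{HL}
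\sup_{x\in\R}|h(t,x)-h^E(t,x)|\le C\Lambda\log\Big(2+\frac{M^2t}{\Lambda}\Big).
\end{equation}
\item[(2)] Let $\Psi(\xi)=\min(\xi^2,\xi^4)$. If $T\ge\Lambda/M^2$ and $I$ is an interval of length $MT$, then
\begin{equation}\label{strong}
\frac1{T|I|}\int_0^T\!\!\int_I\Psi\Big(\frac{u-u^E}{M}\Big)dx\,dt\le \frac{C\Lambda}{M^2T}\log^2\Big(2+\frac{M^2T}{\Lambda}\Big).
\end{equation}
\end{enumerate}
\end{theorem}

No derivative of $u_0$ enters these bounds. Without dispersion, a logarithmic factor in the rate is known to be necessary; see \cite{CD}. The next statement shows that \eqref{absorb} has the right size and that \eqref{HL} is optimal up to the logarithm.

\begin{proposition}\label{prop:sharp}
Let $\tilde u$ be the traveling wave joining $u_->u_+$.
\begin{enumerate}
\item[(1)] For every $Y$, we have $\|\tilde u-\bar u^Y\|^2\ge s^2W/9$.
\item[(2)] If $\sigma=0$ and $u_0=\tilde u$, then $\liminf_{t\to\infty}\sup_x|h-h^E|\ge(\e+s\delta/\e)/36$.
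\item[(3)] If $\kappa$ is large enough, there are arbitrarily small smooth perturbations of $\tilde u$ for which $\inf_Y\|u(t)-\tilde u(\cdot-Y)\|$ initially increases.
\end{enumerate}
\end{proposition}

Section \ref{sec:idea} states two structural theorems on solutions of \eqref{kdvb} and explains the method. They are proved in Section \ref{sec:structure}. Sections \ref{sec:main} and \ref{sec:limit} prove Theorems \ref{thm:main} and \ref{thm:limit}. Proposition \ref{prop:sharp} is proved in the appendix.

\section{Properties of Solutions and Main Ideas of Proofs}\label{sec:idea}

\subsection{Structural Properties of Solutions}
Equation \eqref{kdvb} has no pointwise maximum principle. As a substitute for $\sup u$ we use the bottom of the spectrum of the Lax operator \cite{Lax}:
\[
\Mc[u]=-\inf\operatorname{spec}(-6\delta\partial_x^2-u)=\sup_{\|f\|=1}\int_\R(uf^2-6\delta f_x^2)\,dx .
\]
Clearly $\max(u_-,u_+)\le\Mc[u]\le\sup u$. From now on, $\ell=\delta/\e$.

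\begin{theorem}\label{thm:height}
The function $t\mapsto\Mc[u(t)]$ is nonincreasing. Moreover, for $0\le t_0<t_1$,
\begin{equation}\label{decay}
\Mc[u(t_1)]\le 2B_*+\frac{12\ell}{t_1-t_0},\qquad
B_*=\sup_{t_0\le t\le t_1}\ \sup_{x\in\R}\ \frac1\ell\int_{x-\ell}^{x+\ell}|u(t,y)|\,dy .
\end{equation}
\end{theorem}

Suppose $\Mc[u(t_0)]\le M$ with $M>0$. Measure $u$, $x$, $t$ in the units $M$, $L$, $L/M$, where $L=\max(\e/M,\sqrt{6\delta/M})$. In these units,
\begin{equation}\label{norm}
\max(\e,6\delta)=1,\qquad \Mc[u(t)]\le1\quad\text{for }t\ge t_0 .
\end{equation}
Under \eqref{norm}, the quantity $\Lambda=\e+\ell$ is comparable to $1/\e$.

We next introduce local averages. With $\chi(x)=\frac12\operatorname{sech}^2x$, set
\[
\av f=\av f(z)=\int_\R\chi(x-z)f(x)\,dx,\qquad H=\av h,\quad m=\av u,\quad D=\av{u_x^2}.
\]
We have $|\chi^{(j)}|\le C\chi$ for $j\le3$, and $\int_x^\infty\chi\le\chi(x)$ for $x\ge0$. The latter bound and an integration by parts on each side of $z$ give
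\begin{equation}\label{poinc}
\av{(f-\av f)^2}\le\av{(f-f(z))^2}\le4\av{f_x^2}.
\end{equation}
For parameters $k\in[-2,2]$ and $a\in[0,1]$, define
\begin{equation}\label{defs}
\begin{aligned}
d&=m-k,\qquad \eta=\tfrac12\av{(u-k)^2}+\tfrac12a^2,\\
p&=\av{\tfrac12(u-k)^2-\e u_x+\delta u_{xx}}-\tfrac16a^2,\\
q&=\av{\tfrac13(u-k)^3-\e(u-k)u_x+\delta(u-k)u_{xx}-\tfrac\delta2u_x^2},\\
J&=dq-p\eta .
\end{aligned}
\end{equation}
When $k$ depends on $(t,z)$, it is held fixed inside the averages.

\begin{lemma}\label{lem:id}
Let $\varphi(t,z)$, $k=\varphi_z$ and $a(t)$ be locally Lipschitz. Put $V=H-\varphi$ and $r=\varphi_t+\frac12k^2+\frac16a^2$. Then $V_z=d$ and $V_t+kV_z=-p-r$. For every $G\in C^1(\R)$,
\begin{multline}\label{id}
\partial_t\big(G(V)\eta\big)+\partial_z\big(G(V)(k\eta+q)\big)\\
=G'(V)(J-r\eta)-G(V)\Big(\e D+d\,r_z+k_z\big(p-\tfrac13a^2\big)-a\dot a\Big).
\end{multline}
\end{lemma}

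\begin{proof}
The formulas for $V$ follow by averaging \eqref{pot}. Let $\eta_0=\eta-a^2/2$. For constant $k$, multiplying \eqref{kdvb} by $u-k$ and averaging gives
\[
\partial_t\eta_0+\partial_z(k\eta_0+q)=-\e D .
\]
We have $\partial_k\eta_0=-d$ and $\partial_k(k\eta_0+q)=-kd-p-a^2/6$. Since $r_z=k_t+kk_z$, for variable $k$ and $a$ we obtain
\[
\partial_t\eta+\partial_z(k\eta+q)=-\e D-d\,r_z-k_z(p-a^2/3)+a\dot a .
\]
The product rule gives \eqref{id}.
\end{proof}

The second structural theorem gives a sign to the main terms of \eqref{id}.

\begin{theorem}\label{thm:int}
There are absolute constants $c_0,c\in(0,1)$ with the following property. Assume \eqref{norm} and fix $t>t_0$. Let $V$ be a $C^1$ function with $V_z=d$, where $|k(z)|\le2$ and $0\le a\le1$. Let $G>0$ have a locally Lipschitz derivative, with
\begin{equation}\label{adm}
0<-G'\le c_0\e\,G,\qquad |G''|\le c_0|G'| .
\end{equation}
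If $G(V)\big(D+(d^2-a^2)^2\big)$ is integrable, then
\begin{equation}\label{key}
\int_\R\big(G'(V)J-\e G(V)D\big)dz\le-\int_\R\Big(c|G'(V)|(d^2-a^2)^2+\frac\e2G(V)D\Big)dz .
\end{equation}
\end{theorem}

\subsection{Idea for the Proofs of Theorems \ref{thm:main} and \ref{thm:limit}}
Take $\sigma=0$, and first omit viscosity, dispersion and averaging. With $V=h+s^2t/6$, the entropy inequality formally gives
\begin{equation}\label{model}
\partial_t\Big(G(V)\frac{u^2+s^2}2\Big)+\partial_x\Big(G(V)\frac{u^3}3\Big)\le\frac1{12}G'(V)(u^2-s^2)^2\le0
\end{equation}
for every positive decreasing $G$. The product $G(V)u$ is an exact derivative. Hence the density in \eqref{model} may be replaced by $\frac12G(V)(u-\bar u^Y)^2$, for any $Y$, at the price of a term evaluated at $Y$. In particular, no shift has to be constructed.

The maximum of $V$ decreases linearly in time. So a weight that is close to $1$ everywhere at a final time is exponentially small near the shock at earlier times. This is why errors made in the shock layer do not accumulate.

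For Theorem \ref{thm:limit}, we subtract from $h$ a backward fundamental solution of the Hamilton--Jacobi equation and take $G$ exponential. This gives the lower bound in the Hopf--Lax formula. The upper bound follows from convexity alone.

The quartic expression in \eqref{model} is the one behind Tartar's compensated compactness argument \cite{Tartar} and behind Varadhan's interaction identity, as used in \cite{GP}. De Lellis--Otto--Westdickenberg \cite{DOW} applied it on sublevel sets of the potential to show that one entropy suffices for the Burgers equation; see \cite{LO} for a quantitative form. The functional \eqref{model} can be viewed as a Lyapunov version of their argument.

\subsection{Idea for the Proof of Theorem \ref{thm:int}}
Dispersion adds the term $\frac32\delta|G'(V)|uu_x^2$ to \eqref{model}. Viscosity would absorb it if $u$ were bounded above, but we have no such bound uniformly in the coefficients. After averaging, the factor $u$ becomes $m$, and Theorem \ref{thm:height} bounds $m$ from above.

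Averaging creates a new bad term, the square of the local energy. To handle it we use the Miura representation $1-u=\sqrt{6\delta}\,v_x+v^2$ \cite{Miura,KPST}. For large $v$, the leading part of $J$ compares the velocities of mass and energy for the defocusing modified KdV equation. Its sign is a variant of Tao's monotonicity formula \cite{Tao}, which Dodson \cite{Dodson} used in localized form. We prove the version we need in Lemma \ref{lem:large}.

\section{Proof of Theorems \ref{thm:height} and \ref{thm:int}: Structural Properties}\label{sec:structure}
In this section $\hbar=\sqrt{6\delta}$. We use twice that a global solution of $\hbar v_x+v^2=f$ is bounded when $f$ is bounded. Indeed, if $v^2>\sup|f|$ at some point, then $v$ blows up at a finite distance from it.

\subsection{Proof of Theorem \ref{thm:height}}
\step{1} We first compute the evolution of the lowest eigenvalue. Let $b$ be smooth with bounded derivatives, let $b\to u_\pm$ at $\pm\infty$, and suppose
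\[
b_t+bb_x+\delta b_{xxx}-\e b_{xx}=-f .
\]
Whenever $\Mc[b]>\max(u_-,u_+)$, the number $-\Mc[b]$ is a simple isolated eigenvalue. Let $\psi>0$ be its normalized eigenfunction, which decays exponentially. Then $\frac d{dt}\Mc[b]=\int b_t\psi^2$.

The function $v=\hbar\psi_x/\psi$ satisfies $\hbar v_x+v^2=\Mc[b]-b$. Consequently
\begin{equation}\label{ric}
b_x\psi^2=-\hbar(v_x\psi^2)_x,\qquad \hbar(\psi^2)_x=2v\psi^2,\qquad \hbar^2(\psi^2)_{xx}=(2\hbar v_x+4v^2)\psi^2 .
\end{equation}
Integration by parts gives $\int b_{xx}\psi^2=-2\int v_x^2\psi^2$, and
\[
\int(bb_x+\delta b_{xxx})\psi^2=\int b_x\psi^2\Big(\Mc[b]-\frac23\hbar v_x-\frac13v^2\Big)=-\frac{\hbar^2}3\int(v_x^2\psi^2)_x=0 .
\]
Therefore
\begin{equation}\label{eig}
\frac d{dt}\Mc[b]=-2\e\int v_x^2\psi^2-\int f\psi^2 .
\end{equation}
Take $b=u$ and $f=0$. The function $\Mc[u(t)]$ is continuous and never smaller than $\max(u_-,u_+)$, so it is nonincreasing.

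\step{2} Let a subscript $\ell$ denote the mean over $[x-\ell,x+\ell]$. Put
\[
\theta=\frac{h-h_\ell}{3\ell},\qquad b=u-\theta .
\]
The function $h-h_\ell$ is the convolution of $u$ with $\frac12\operatorname{sgn}(x)(1-|x|/\ell)_+$. Hence $|\theta|\le B_*/6$ and $\theta\to0$ at infinity. Also $|u_\ell|\le B_*/2$ and $|u_\pm|\le B_*/2$. By \eqref{pot}, Step 1 applies to $b$ with
\[
f=\frac{(u^2)_\ell-u^2}{6\ell}+u\theta_x+\theta b_x,\qquad \theta_x=\frac{u-u_\ell}{3\ell}.
\]
By \eqref{ric}, $\int\theta b_x\psi^2=\hbar\int\theta_xv_x\psi^2$. Since $(u^2)_\ell\ge u_\ell^2$ and $\hbar^2/(3\ell)=2\e$,
\[
\int f\psi^2\ge\frac1{3\ell}\int\Big(\frac12(u-u_\ell)^2+\hbar(u-u_\ell)v_x\Big)\psi^2
\ge\frac1{12\ell}\int(u-u_\ell)^2\psi^2-2\e\int v_x^2\psi^2 .
\]
Moreover, $\int(u-u_\ell)\psi^2\ge\int b\psi^2-B_*\ge\Mc[b]-B_*$. Thus \eqref{eig} yields
\[
\frac d{dt}\Mc[b]\le-\frac{(\Mc[b]-B_*)^2}{12\ell}\qquad\text{whenever }\Mc[b]>B_* .
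\]
It follows that $\Mc[b(t_1)]\le B_*+12\ell/(t_1-t_0)$. Since $|\Mc[u]-\Mc[b]|\le B_*/6$, we obtain \eqref{decay}. \qed

\subsection{Pointwise Estimates for the Interaction Term}
Assume \eqref{norm} and fix $t>t_0$. Then $\e,\hbar\le1$. In this subsection only, a prime denotes $\hbar\partial_x$.

Put $n=1-u$. The operator $-\hbar^2\partial_x^2+n$ is nonnegative. By Sturm theory, $\psi''=n\psi$ has a positive solution on $\R$; see also \cite{KPST}. The function $v=\psi'/\psi$ is smooth, is bounded with its derivatives, and satisfies
\begin{equation}\label{miura}
n=v'+v^2 .
\end{equation}
With $\beta=-2\hbar\tanh(x-z)$, integration by parts reads $\av{f'}=-\av{\beta f}$. Hence
\begin{equation}\label{A}
A:=\av{(v-\beta/2)^2}=1-m+\hbar^2/3 .
\end{equation}
Set $\mu=3-m$. Then $\mu\ge1$ and $\mu=A+O(1)$. By \eqref{miura} and \eqref{A},
\begin{equation}\label{harnack}
\av{v^2}+|d|+|m_z|+|m_{zz}|\le C_*\mu
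\end{equation}
for an absolute constant $C_*$.

\begin{lemma}\label{lem:large}
There is an absolute constant $\mu_0\ge6$ such that, at every point where $\mu\ge\mu_0$,
\[
J\ge c(d^2-a^2)^2+c\sqrt\mu\,\av{|u|^3}-CD .
\]
\end{lemma}

\begin{proof}
Put $B=\av{n^2}$ and $K=\av{\frac14n'^2+\frac13n^3}$. We rewrite $q$ as
\[
q=\av{\tfrac13(u-k)^3-\tfrac14n'^2}+\av{\tfrac\delta2((u-k)^2)_{xx}-\tfrac\e2((u-k)^2)_x}.
\]
For large $\mu$ we have $B\ge c\mu^2$. Together with \eqref{harnack}, this gives
\[
d=-A+O(1),\qquad q=-K+O(B),\qquad p=\tfrac12B+O(\mu),\qquad \eta=\tfrac12B+O(\mu).
\]
Therefore
\begin{equation}\label{J1}
J\ge AK-\tfrac14B^2-C(|K|+\mu B).
\end{equation}

Let $\rho=v''+\frac23vv'-v^3$. Expanding by means of \eqref{miura} gives the two identities
\begin{align}
n^2&=-v\rho+\big(vv'+\tfrac89v^3\big)',\label{alg1}\\
\tfrac14n'^2+\tfrac13n^3&=\tfrac14\rho^2+\tfrac7{18}v^2v'^2+\tfrac1{12}v^6
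+\big(\tfrac13vv'^2+\tfrac12v^3v'+\tfrac4{15}v^5\big)'.\label{alg2}
\end{align}
Define
\[
Z=\av{\rho^2},\qquad F=\av{v^2v'^2+v^6},\qquad B_1=\sqrt{AZ}+\sqrt F .
\]
For large $\mu$ we have $F\ge\av{v^2}^3\ge c\mu^3\ge1$. Also $\rho=n'-\frac43vv'-v^3$. Thus
\begin{equation}\label{aux}
Z\le C(D+F),\qquad \mu B_1\le C(Z+F).
\end{equation}

Moving both derivatives in $\av{\beta v''}$ onto the kernel shows that $|\av{\beta\rho}|\le C\sqrt F$. So \eqref{alg1} and \eqref{A} give
\begin{equation}\label{B}
B=-\av{(v-\beta/2)\rho}+O(\sqrt F)\le\sqrt{AZ}+C\sqrt F .
\end{equation}
Since $n^2=v'^2+v^4+\frac23(v^3)'$, we also have $\av{v'^2+v^4}\le CB_1$. The average of the last term of \eqref{alg2} is therefore bounded in absolute value by
\[
C\av{|v|v'^2+|v^3v'|+|v|^5}\le C\sqrt{FB_1}\le\tfrac1{24}F+CB_1 .
\]
Hence
\begin{equation}\label{K}
K\ge\tfrac14Z+\tfrac1{24}F-CB_1,\qquad |K|\le C(Z+F).
\end{equation}

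Insert \eqref{B} and \eqref{K} into \eqref{J1}. The two terms $\frac14AZ$ cancel. By \eqref{aux} and Young's inequality, for $\mu\ge\mu_0$ large enough,
\begin{equation}\label{J2}
J\ge\tfrac1{24}AF-C\big(\sqrt{AFZ}+Z+F\big)\ge c\mu F-CD .
\end{equation}

We have $(d^2-a^2)^2\le C\mu^4\le C\mu F$. Finally, average the identity $|v'|^3=(vv'|v'|)'-2v|v'|v''$. Since $\av{v'^2+v''^2}\le C(Z+F)$, we get $\av{|u|^3}\le C(F+\sqrt{FZ})$. Thus $\sqrt\mu\,\av{|u|^3}\le C(\mu F+D)$, and the lemma follows from \eqref{J2}.
\end{proof}

\begin{lemma}\label{lem:small}
At a point $z$ where $\mu\le\mu_0$, put $w=u-m(z)$. Then
\[
J\ge\tfrac1{24}(d^2-a^2)^2-C\big(D+\av{|w|^3}\big).
\]
\end{lemma}

\begin{proof}
Let
\[
S=\av{w^2},\qquad P=\tfrac12S+\av{\delta u_{xx}-\e u_x},\qquad
Q=\av{\tfrac13w^3-\e ww_x+\delta ww_{xx}-\tfrac\delta2w_x^2}.
\]
Then $\eta=\frac12(d^2+S+a^2)$, $p=\frac12d^2+P-\frac16a^2$ and $q=\frac13d^3+d(\frac12S+P)+Q$. It follows that
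\begin{equation}\label{J3}
J=\tfrac1{12}(d^2-a^2)^2+\tfrac12(d^2-a^2)P+\big(\tfrac14d^2+\tfrac1{12}a^2\big)S+dQ-\tfrac12SP .
\end{equation}
By \eqref{poinc} and integration by parts,
\[
S\le4D,\qquad |P|\le\tfrac12S+C\sqrt D,\qquad |Q|\le C\big(D+\av{|w|^3}\big).
\]

It remains to bound $S^2$. We have $(\sqrt\chi)_{xx}\ge-\sqrt\chi$. Testing $\Mc[u]\le1$ with $\sqrt{\chi(\cdot-z)}\,f$ therefore shows that the quadratic form $\av{f_x^2+(2-u)f^2}$ is nonnegative. Its Cauchy--Schwarz inequality for the pair $1,w$ gives
\[
S^2\le(2-m)\big(D+(2-m)S-\av{w^3}\big)\le C\big(D+\av{|w|^3}\big).
\]
As $|d|\le C$, Young's inequality in \eqref{J3} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:int}}
Let $g=-G'(V)$. By \eqref{adm} and \eqref{harnack},
\begin{equation}\label{loglip}
|(\log g)_z|\le c_0C_*\mu,\qquad |(\log\mu)_z|\le C_* .
\end{equation}
Identity \eqref{J3} holds at every point and $u$ is bounded, so all integrals below are finite. We shall absorb the cubic term of Lemma \ref{lem:small} into the cubic gain of Lemma \ref{lem:large}.

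Let $\mu_1>e^{2C_*}\mu_0$ be a constant to be chosen, and require $c_0C_*\mu_1\le1$. Let $I=(z_-,z_+)$ be a component of $\{\mu<\mu_1\}$ that meets $\{\mu\le\mu_0\}$. For each finite endpoint $z_\pm$, let $I_\pm\subset I$ be the adjacent unit interval. By \eqref{loglip}, these intervals are disjoint, and $\mu\ge e^{-C_*}\mu_1>\mu_0$ on them. Terms belonging to an infinite endpoint are omitted below.

\step{1} Fix $z\in I$ with $\mu(z)\le\mu_0$, and let $w=u-m(z)$. On a unit interval $I'$ that meets $I$, \eqref{harnack} gives $\int_{I'}v^2\le C\mu_1$. Let $\Omega$ be the primitive of $w$ on $I'$ with mean zero. By \eqref{miura} and Poincar\'e's inequality,
\[
\|\Omega\|_{L^2(I')}\le C\min\big(\mu_1,\|w\|_{L^2(I')}\big).
\]
The Gagliardo--Nirenberg inequality then gives
\[
\int_{I'}|w|^3\le C\|\Omega\|_{L^2(I')}^{5/4}\|\Omega\|_{H^2(I')}^{7/4}\le C\mu_1\int_{I'}(w^2+w_x^2).
\]
We sum with the weight $\chi(\cdot-z)$ and use \eqref{poinc}. The contribution of $I$ to $\av{|w|^3}(z)$ is thus at most $C\mu_1D(z)$.

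For $x\ge z_+$ and $z'\in I_+$, we have $\chi(x-z)\le Ce^{-2(z_+-z)}\chi(x-z')$. Also $|m(z)|^3\le C\av{|u|^3}(z')$, because $|m(z')|\ge3$. The same holds on the left. Therefore
\begin{equation}\label{cubic}
\av{|w|^3}(z)\le C\mu_1D(z)+C\sum_\pm e^{-2|z-z_\pm|}\int_{I_\pm}\av{|u|^3}\,dz',
\end{equation}
with $C$ independent of $\mu_1$.

\step{2} On $I$ we have $|(\log g)_z|\le1$, so $g(z)\le Ce^{|z-z_\pm|}\inf_{I_\pm}g$. Multiply \eqref{cubic} by $g(z)$, integrate, and sum over the components. This gives
\[
\int_{\{\mu\le\mu_0\}}g\,\av{|w|^3}\le C\mu_1\int_\R gD+\frac C{\sqrt{\mu_1}}\int_{\{\mu>\mu_0\}}g\sqrt\mu\,\av{|u|^3}.
\]
Fix $\mu_1$ large. Lemmas \ref{lem:large} and \ref{lem:small} now imply
\[
\int_\R gJ\ge c\int_\R g(d^2-a^2)^2-C\int_\R gD ,
\]
with $c$ and $C$ independent of $c_0$. Since $g\le c_0\e G(V)$, we obtain \eqref{key} by taking $c_0$ so small that also $Cc_0\le1/2$. \qed

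\section{Proof of Theorem \ref{thm:main}: Uniform Stability}\label{sec:main}

\subsection{An Upper Bound for the Potential}
The following lemma holds for arbitrary $u_\pm$. It is used again in Section \ref{sec:limit}.

\begin{lemma}\label{lem:upper}
If $\e,\delta\le1$, then for all $t_0\ge0$, $T>0$ and $y,z\in\R$,
\[
H(t_0+T,z)\le H(t_0,y)+\frac{(z-y)^2}{2T}+C\log(2+T).
\]
\end{lemma}

\begin{proof}
We may take $t_0=0$. Put
\[
\gamma(t)=y+\frac tT(z-y),\qquad \lambda(t)^2=1+\frac{t(T-t)}T,\qquad
\omega(t,x)=\frac1\lambda\chi\Big(\frac{x-\gamma}\lambda\Big).
\]
Then $\omega_t+(b\omega)_x=0$, where $b=\dot\gamma+\dot\lambda(x-\gamma)/\lambda$. By \eqref{pot},
\[
\frac d{dt}\int h\omega=\int\Big(ub_1-\frac{u^2}2\Big)\omega\le\frac12\int b_1^2\omega,
\qquad b_1=b-\e\frac{\omega_x}\omega-\delta\frac{\omega_{xx}}\omega .
\]
The function $b_1-\dot\gamma$ has mean zero with respect to $\omega$, and $|\dot\lambda|\le1/\lambda\le1$. Hence the right-hand side is at most $\dot\gamma^2/2+C\lambda^{-2}$. Integrate over $[0,T]$.
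\end{proof}

\subsection{The Lyapunov Functional}
By Galilean invariance, we assume $u_\pm=\mp s$ for the rest of this section. Write
\[
\mathsf d(t)=\min_Y\|u(t)-\bar u^Y\|=\|u(t)-\bar u^{X(t)}\| .
\]

\begin{proposition}\label{prop:main}
Suppose $\Mc[u(t_0)]\le M$, and put $\Lambda=\e+M\ell$. Then for all $T\ge t_0$,
\begin{equation}\label{P1}
\mathsf d(T)^2\le\big(\mathsf d(t_0)+Cs\sqrt W\big)^2+Cs\ell M .
\end{equation}
Moreover, there is a function $\xi(t)$ such that, for every $R\ge0$,
\begin{equation}\label{P2}
\limsup_{T\to\infty}\int_{|x-\xi(T)|>R}|u(T)-\bar u^{\xi(T)}|^2dx\le Cs\Lambda e^{-sR/(C\Lambda)} .
\end{equation}
\end{proposition}

\begin{proof}
Both statements are invariant under the change of units, so we assume $M=1$ and \eqref{norm}. Then $s\le1$ and $W\ge\e+\ell\ge1/6$.

\step{1} Take $k=0$, $a=s$ and $V=H+s^2t/6+\beta_0$, with a constant $\beta_0$. Then $r=0$, $V_z=m$ and $V_t=-p$. Let $\alpha=c_0\e$, and define
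\[
G(V)=\begin{cases}e^{-\alpha V},&V\ge0,\\ 1+\e(1-e^{c_0V}),&V\le0,\end{cases}
\qquad \widehat G(V)=\int_V^\infty G .
\]
This weight satisfies \eqref{adm} and $G\le1+\e\le2$. For $Y\in\R$, put
\[
e_Y(t,z)=\eta-\bar u^Y(z)\,m=\tfrac12\av{(u-\bar u^Y(z))^2},\qquad E_Y(t)=\int_\R e_Y\,dz .
\]
The triangle inequality for the measure $\chi(x-z)\,dx\,dz$ gives
\begin{equation}\label{compare}
\big|\sqrt{2E_Y(t)}-\|u(t)-\bar u^Y\|\big|\le Cs\le Cs\sqrt W .
\end{equation}

Our functional is
\begin{equation}\label{L}
\Lc(t)=\int_\R G(V)\,e_Y\,dz-2s\,\widehat G(V(t,Y)).
\end{equation}
Since $G(V)m=-\partial_z\widehat G(V)$, it is the limit as $R\to\infty$ of
\[
\Lc_R(t)=\int_{-R}^RG(V)\eta\,dz-s\widehat G(V(t,R))-s\widehat G(V(t,-R)).
\]
In particular, $\Lc$ does not depend on $Y$. By \eqref{id},
\[
\dot\Lc_R=\int_{-R}^R\big(G'(V)J-\e G(V)D\big)dz-G(V)(q+sp)\big|_{z=R}+G(V)(q-sp)\big|_{z=-R}.
\]
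As $z\to\pm\infty$ we have $p\to s^2/3$ and $q\to\mp s^3/3$, locally uniformly in $t>0$. So the boundary terms tend to zero. Both $D$ and $(m^2-s^2)^2$ are integrable, and Theorem \ref{thm:int} gives
\begin{equation}\label{mono}
\Lc(T)\le\Lc(t_0)\qquad\text{for every choice of }\beta_0 .
\end{equation}

\step{2} Since $H(T,z)\to-\infty$ as $|z|\to\infty$, the function $H(T,\cdot)$ has a maximum point $\xi=\xi(T)$. Let $E_*=E_{X(t_0)}(t_0)$. Given $N\ge0$, choose $\beta_0$ so that $V(T,\xi)=-N$. Then
\[
G(V(T,\cdot))\ge G(-N)\ge1,\qquad \widehat G(-N)\le2N+1/\alpha .
\]
We use \eqref{L} with $Y=\xi$ at time $T$, and with $Y=X(t_0)$ at time $t_0$. By \eqref{mono},
\[
G(-N)E_\xi(T)\le(1+\e)E_*+2s(2N+1/\alpha).
\]
Since $1+\e=G(-N)+\e e^{-c_0N}$, it follows that
\[
E_\xi(T)\le(1+\e e^{-c_0N})E_*+4sN+2s/\alpha .
\]
Take $N=\sqrt{\e E_*/s}$, so that $\e E_*e^{-c_0N}\le Cs$. We obtain
\[
E_\xi(T)\le E_*+4\sqrt{s\e E_*}+Cs(\e+\ell).
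\]
As $s\e\le s^2W$, this estimate and \eqref{compare} prove \eqref{P1}.

\step{3} Since $u(t_0)-\bar u\in L^2$, we have $H(t_0,y)\le-\frac9{10}s|y|+O(1)$. Apply Lemma \ref{lem:upper} with $y=z\pm s(T-t_0)$, the sign being that of $z$. This gives
\[
\max_zH(T,z)\le-\tfrac25s^2T+O(\log T)\qquad\text{as }T\to\infty .
\]
Fix $N\ge0$, and now choose $\beta_0=\beta_0(T)$ so that $V(T,\xi(T))=N$. Since $\frac25>\frac16$, we have $\beta_0(T)\to+\infty$. By dominated convergence, $\Lc(t_0)\to0$.

Let $\Delta(z)=H(T,\xi)-H(T,z)\ge0$. We have
\[
G(N-\Delta)\ge\min\big(1,e^{-\alpha(N-\Delta)}\big),\qquad \widehat G(N)=e^{-\alpha N}/\alpha .
\]
Thus \eqref{mono} gives
\begin{equation}\label{weighted}
\limsup_{T\to\infty}\int_\R\min\big(e^{\alpha N},e^{\alpha\Delta}\big)\,e_\xi\,dz\le\frac{2s}\alpha .
\end{equation}
In particular, $E_\xi(T)\le3s/\alpha$ for large $T$. Since $(m-\bar u^\xi)^2\le2e_\xi$,
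\[
\Delta(z)\ge s|z-\xi|-\sqrt{2E_\xi|z-\xi|}\ge\frac s2|z-\xi|-\frac3\alpha .
\]
Finally, $\chi$ is even, so
\[
\int_{|x-\xi|>R}|u-\bar u^\xi|^2dx\le4\int_{|z-\xi|>R}e_\xi\,dz .
\]
Taking $N=sR/2$ in \eqref{weighted} proves \eqref{P2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We return to the original units. The decay estimate \eqref{decay} will remove the dependence on $M$.

\paragraph{Proof of \eqref{stab}.}
Let $\phi=-s\tanh(x/W)$ and $w=u-\phi$. Then $\|\phi-\bar u\|\le Cs\sqrt W$, and
\begin{equation}\label{energy}
\frac12\frac d{dt}\|w\|^2=-\e\|w_x\|^2-\frac12\int\phi_xw^2-\int w\,(\phi\phi_x-\e\phi_{xx}+\delta\phi_{xxx}).
\end{equation}
Since $\e\le sW$ and $\delta\le sW^2$, this implies
\[
\frac d{dt}\|w\|\le\frac{Cs}W\big(\|w\|+s\sqrt W\big).
\]
Set $t_1=W^{3/2}/\Ec$, so that $t_1\le W/s$. Gronwall's lemma gives
\begin{equation}\label{layer}
\|u(t)-\bar u\|\le\|u_0-\bar u\|+Cs\sqrt W\qquad\text{for }0\le t\le t_1 .
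\end{equation}
On $[0,t_1]$ we therefore have $B_*\le2s+C\Ec/\sqrt\ell$. Put $M=\Mc[u(t_1)]$. By \eqref{decay} and $\ell\le W$,
\[
\ell M\le C\big(s\ell+\sqrt\ell\,\Ec+\ell^2/t_1\big)\le C\sqrt W\,\Ec .
\]
For $T\ge t_1$, estimates \eqref{P1} and \eqref{layer} now give
\[
\mathsf d(T)^2\le\big(\|u_0-\bar u\|+Cs\sqrt W\big)^2+Cs\sqrt W\,\Ec .
\]
After increasing $C$, this is \eqref{stab}.

\paragraph{Proof of \eqref{absorb}.}
Let $\mathsf d_\infty=\limsup_{t\to\infty}\mathsf d(t)$, which is finite by \eqref{stab}. Apply \eqref{decay} on $[t_0/2,t_0]$ with $t_0$ large. We obtain
\[
\Mc[u(t_0)]\le M:=C\big(s+\mathsf d_\infty/\sqrt\ell\big).
\]
By \eqref{P2} with $R=0$,
\[
\mathsf d_\infty^2\le Cs\Lambda\le Cs^2W+Cs\sqrt W\,\mathsf d_\infty .
\]
Hence $\mathsf d_\infty\le Cs\sqrt W$ and $\Lambda\le CsW$. So \eqref{P2} becomes \eqref{absorb} with $\xi$ in place of $X$. For large $t$,
\[
4s^2|X-\xi|=\|\bar u^X-\bar u^\xi\|^2\le Cs^2W .
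\]
We may thus replace $\xi$ by $X$, at the cost of changing $C$.

\paragraph{Proof of \eqref{shift}.}
Fix $T$, and let $R=sT+C_1\Ec^2/s^2$ with $C_1\ge1$ to be chosen. Then $R\ge W$ and $\Ec\le s\sqrt R$. Let $\zeta$ be an even nonnegative cutoff at scale $R$, equal to $1$ on $[-R,R]$ and supported in $[-2R,2R]$. By \eqref{stab},
\[
\int_{-2R}^{2R}|u^2-s^2|\le Cs\Ec\sqrt R,\qquad \int_{-2R}^{2R}|u|\le CsR .
\]
We test \eqref{kdvb} with $\zeta$, and use $\delta/R\le\e$ and $s\e\le\Ec^2$:
\[
\Big|\frac d{dt}\int\zeta u\Big|\le\frac{Cs\Ec}{\sqrt R}+\frac{Cs\e}R\le\frac{Cs\Ec}{\sqrt R}.
\]
Since $T\le R/s$ and $\int\zeta\bar u=0$, another use of \eqref{stab} gives
\[
2s\min(|X(T)|,R)\le\Big|\int\zeta\bar u^{X(T)}\Big|\le C\Ec\sqrt R ,
\]
with $C$ independent of $C_1$. For large $C_1$, the right-hand side is less than $2sR$. Thus $|X(T)|\le C\Ec\sqrt R/s$, which is \eqref{shift}. \qed

\section{Proof of Theorem \ref{thm:limit}: Zero Viscosity-Dispersion Limits}\label{sec:limit}
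After a change of units, we assume $M=1$ and \eqref{norm} with $t_0=0$. Then $|u^E|\le1$, and $h^E$ is $1$-Lipschitz in each variable.

For $0<\alpha\le c_0\e$, the weight $G(V)=e^{-\alpha V}$ satisfies \eqref{adm}. Each $V$ below grows at least linearly as $|z|\to\infty$, so there are no boundary terms. Note that $|p-a^2/3|\le\eta+C\sqrt D$. By \eqref{id} and \eqref{key}, the integral $\Ic(t)=\int e^{-\alpha V}\eta\,dz$ satisfies
\begin{multline}\label{exp}
\dot\Ic+\int e^{-\alpha V}\Big(c\alpha(d^2-a^2)^2+\frac\e2D\Big)dz\\
\le\int e^{-\alpha V}\Big(\alpha|r|\eta+|d\,r_z|+|k_z|(\eta+C\sqrt D)+a\dot a\Big)dz .
\end{multline}

\subsection{The Averaged Potential}
We first show that
\begin{equation}\label{avHL}
|H(T,z_0)-h^E(T,z_0)|\le\frac C\e\log(2+\e T)\qquad\text{for all }T>0,\ z_0\in\R .
\end{equation}
The upper bound on $H-h^E$ follows from Lemma \ref{lem:upper}. Indeed, $|H-h|\le C$ at $t=0$, and $\log(2+T)\le C\e^{-1}\log(2+\e T)$.

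For the lower bound, let $\Phi(y)=y^2/2$ for $|y|\le2$, and $\Phi(y)=2|y|-2$ otherwise. For $0\le t\le T$, set
\[
\alpha=c_0\e,\qquad \tau=T-t+\frac1\alpha,\qquad a^2=\frac1{\alpha\tau},\qquad
\varphi=-\tau\Phi\Big(\frac{z-z_0}\tau\Big)-\frac16\int_0^ta^2 .
\]
Then $r=0$, $|k|\le2$, $|k_z|\le1/\tau$ and $a\le1$. Moreover $a\dot a=a^2/(2\tau)\le\eta/\tau$, and
\[
\frac{C\sqrt D}\tau\le\frac\e2D+\frac C{\e\tau^2}\le\frac\e2D+\frac{C\eta}\tau .
\]
So \eqref{exp} gives $\dot\Ic\le C\Ic/\tau$, and
\begin{equation}\label{growth}
\Ic(T)\le(1+\alpha T)^C\Ic(0).
\end{equation}

At $t=T$ we have $a=1$, and hence $\eta\ge|d|=|V_z|$. Therefore
\[
e^{-\alpha V(T,z_0)}\le\alpha\Ic(T),\qquad V(T,z_0)=H(T,z_0)+\frac1{6\alpha}\log(1+\alpha T).
\]
At $t=0$ we have $\eta\le C$. Let $\tau_0=T+1/\alpha$. The Hopf--Lax formula and the bound $|u_0|\le1$ give
\[
V(0,z)\ge h^E(\tau_0,z_0)+(|z-z_0|-2\tau_0)_+-C .
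\]
Since $h^E(\tau_0,z_0)\ge h^E(T,z_0)-1/\alpha$, it follows that
\[
\alpha\Ic(0)\le C(1+\alpha T)e^{-\alpha h^E(T,z_0)} .
\]
Taking logarithms in \eqref{growth} completes the proof of \eqref{avHL}.

\subsection{Proof of \eqref{HL} and \eqref{strong}}
\step{1} Fix $T$ and $z_0$. Let $\Gamma=C_1\e^{-1}\log(2+\e T)$, where $C_1$ is a large absolute constant, and let $\alpha=1/\Gamma$. Let $\omega$ be a smooth nonnegative mollifier in space at scale $\Gamma$, supported in $[-\Gamma,\Gamma]$. For $R\ge\Gamma$, take $a=0$ and
\[
\varphi=\omega*h^E-\Gamma\sqrt{1+(z-z_0)^2/R^2}.
\]
By \eqref{avHL}, the weight $e^{-\alpha V}$ is comparable to $e^{-|z-z_0|/R}$ for $0\le t\le T$. Put
\[
O(t,z)=\operatorname*{osc}_{[z-\Gamma,z+\Gamma]}u^E(t,\cdot)+\Gamma/R\le3 .
\]
Here $r=\frac12k^2-\frac12\omega*(u^E)^2$, so
\[
|k|\le2,\qquad |k-u^E|+|r|\le C\,O,\qquad |k_z|+|r_z|\le C\alpha\,O .
\]
By \eqref{poinc}, $\eta\le d^2/2+2D$. The bracket on the right of \eqref{exp} is therefore at most
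\[
C\alpha\,O\,\big(d^2+|d|+D+\sqrt D\big)\le\frac c2\alpha d^4+C\alpha D+C\alpha\,O .
\]
For large $C_1$, the term $C\alpha D$ is absorbed by $\e D/2$. We obtain
\begin{equation}\label{final}
\Gamma\dot\Ic+c\int e^{-\alpha V}(d^4+D)\,dz\le C\int e^{-\alpha V}O\,dz,\qquad \Ic(0)\le CR .
\end{equation}

\step{2} Take $R=\Gamma$. Since $\eta\le C(d^4+D+1)$, inequality \eqref{final} gives $\Gamma\dot\Ic+c\Ic\le C\Gamma$. Hence $\Ic(T)\le C\Gamma$. Translates of $\chi$ by at most one are comparable, so $\av{u^2}(T,z_0)\le C\Gamma$. By \eqref{poinc},
\[
|h-H|(T,z_0)\le C\sqrt\Gamma\le C\Gamma .
\]
Together with \eqref{avHL}, this proves \eqref{HL}.

\step{3} Let $T\ge\Lambda$, so that $\Gamma\le CT$. Take $R=T+\Gamma$, and let $z_0$ be the midpoint of $I$. By Oleinik's inequality $u^E_x\le1/t$, the variation of $u^E(t)$ on an interval of length $R$ is at most $CR/t$ for $t\le T$. Thus
\[
\int e^{-\alpha V}O\,dz\le CR\min(1,\Gamma/t).
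\]
Integrating \eqref{final} in time gives
\[
\int_0^T\!\!\int_I(d^4+D+O)\,dz\,dt\le CT\,\Gamma\log(2+T/\Gamma).
\]
Write $u-u^E=(u-m)+d+(k-u^E)$. By \eqref{poinc}, $(u-m)^2\le4D$. Hence $\Psi(u-u^E)\le C(D+d^4+O)$, and \eqref{strong} follows. \qed

\appendix
\section{Proof of Proposition \ref{prop:sharp}}
We take $\sigma=0$. The profile solves
\begin{equation}\label{ode}
\e\tilde u_x-\delta\tilde u_{xx}=\tfrac12(\tilde u^2-s^2).
\end{equation}

\paragraph{Part (1).}
Let $E=\|\tilde u-\bar u^Y\|^2$. Multiplying \eqref{ode} by $\tilde u_x$ gives $\e\|\tilde u_x\|^2=\frac23s^3$. Squaring \eqref{ode} and using $|\tilde u|\le2s$ gives
\[
\e^2\|\tilde u_x\|^2+\delta^2\|\tilde u_{xx}\|^2\le\tfrac94s^2E .
\]
In particular, $E\ge\frac8{27}s\e$. On a half-line, $\|f_x\|^2\le2\|f\|\|f_{xx}\|$ by the Hardy--Littlewood inequality \cite[Theorem 259]{HLP}. Applying it on each side of $Y$ gives $\|\tilde u_x\|^2\le3sE/\delta$, so $E\ge\frac29s^2\delta/\e$. The two lower bounds prove (1).

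\paragraph{Part (2).}
Choose $Y$ so that $\int(\tilde u-\bar u^Y)=0$, and let $f(x)=\int_{-\infty}^x(\tilde u-\bar u^Y)$. Then $f$ vanishes at $\pm\infty$. For some constant $h_*$,
\[
h(t,x)=h_*-s|x-Y|+f(x)-s^2t/2 .
\]
The Hopf--Lax formula gives
\[
h^E(t,Y)-h(t,Y)=-f(Y)+\min_y\Big(f(y)+\frac{(|y-Y|-st)^2}{2t}\Big)\longrightarrow-f(Y).
\]
Integrating \eqref{ode} gives $\int(\tilde u^2-s^2)=-4s\e$. Hence $E=-4s\e-4sf(Y)$. By (1), $-f(Y)\ge E/(4s)\ge sW/36$.

\paragraph{Part (3).}
We scale so that $s=\delta=1$. Then $\e$ is small. On the last decreasing interval of $\tilde u$, equation \eqref{ode} gives
\[
\tfrac12\tilde u_x^2=\tfrac16(\tilde u+1)^2(2-\tilde u)-\e\int_x^\infty\tilde u_x^2 .
\]
Thus $|\tilde u_x|\le2$ there, and the integral is at most $6$. For small $\e$, it follows that $\tilde u_x\le-1/2$ on the part of this interval where $0\le\tilde u\le1$. That part has length at least $1/2$.

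Consequently, for small $\e$, the form $\mathcal Q(w)=\int(\e w_x^2+\frac12\tilde u_xw^2)$ is negative definite on a two-dimensional space of test functions supported there. This is the form studied in \cite{BBHY}. Choose $w\ne0$ in this space with $\int w\tilde u_x=0$, and let $u_0=\tilde u+\lambda w$.

For small $\lambda\ne0$, the function $Y\mapsto\|u_0-\tilde u(\cdot-Y)\|^2$ has a unique, nondegenerate minimum at $Y=0$. By \eqref{energy} with $\phi=\tilde u$, the time derivative of this minimum at $t=0$ equals $-2\lambda^2\mathcal Q(w)>0$. \qed

\end{document}
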